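\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
{\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tc}{\textsf{TreeCover}}
\newcommand{\menu}{\mathsf{menu}}
\newcommand{\need}{\mathsf{need}}
\newcommand{\dem}{\mathsf{dem}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\Top}{\mathsf{Top}}

\title{An Efficient Approximation Scheme for Total Weighted Tardiness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
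Sequencing jobs on one machine so as to minimize their {\em total weighted tardiness}, $1||\sum w_jT_j$, is one of the classical problems of scheduling theory. It was shown to be strongly NP-hard in 1977, and it has remained open whether it admits a polynomial-time approximation scheme (PTAS). To our knowledge, the best polynomial-time guarantee has been $4+\ve$.

We give a deterministic {\em efficient PTAS}: a $(1+\ve)$-approximation in time $F(\ve)\cdot\poly(\text{input size})$, for arbitrary processing times, weights and due dates. The result extends to job-dependent convex functions of tardiness that obey a doubling condition. We also obtain a PTAS for every ordered norm of the weighted-tardiness vector.

The main obstacle is that processing times cannot be rounded. To get around it, we adapt an idea that Alem\'an Espinosa, Ibrahimpur and Swamy used to respect hard norm budgets in packing problems. We guess how the objective value is spread over buckets of similar items, and fill each bucket greedily. This gives a short list of solutions, independent of the constraints, one of which dominates the optimum. We build such a list for each cell of a hierarchical partition of time, and combine the lists by dynamic programming.
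\end{abstract}

\section{Introduction}\label{intro}
A basic task in scheduling is to order a set of jobs on a machine when they cannot all meet their due dates. The standard way of measuring the damage is to charge each job in proportion to its delay. Job $j$ has a processing time $p_j$, a weight $w_j$ and a due date $d_j$. If it completes at time $C_j$, its {\em tardiness} is $T_j=\max\{0,C_j-d_j\}$. The problem $1||\sum w_jT_j$ asks for an order minimizing $\sum_jw_jT_j$.

The problem is strongly NP-hard~\cite{Lawler77,LenstraRB77}, and so has no fully polynomial-time approximation scheme (FPTAS) unless P${}={}$NP. Lawler~\cite{Lawler82} gave an FPTAS for unit weights in 1982, but progress on general weights has been slow. The first constant factor is due to Bansal and Pruhs~\cite{BansalP14}, and Cheung, Mestre, Shmoys and Verschae~\cite{CheungMSV17} improved it to $4+\ve$. Antoniadis et al.~\cite{AntoniadisHMVW17} obtained a factor of $1+\ve$ in quasi-polynomial time, provided that the input numbers are quasi-polynomially bounded. These three results hold for arbitrary non-decreasing job costs. As far as we know, nothing better has been shown for weighted tardiness itself, and the existence of a PTAS has been open.

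\subsection{Our contributions}\label{contrib}
We settle the approximability of $1||\sum w_jT_j$. An {\em efficient PTAS} (EPTAS) returns a $(1+\ve)$-approximate solution in time $F(\ve)\cdot\poly(\text{input size})$, where the polynomial does not depend on $\ve$. All our algorithms are deterministic, and all numbers are encoded in binary.

\begin{itemize}[leftmargin=*]
\item {\bf Total weighted tardiness.} We give an EPTAS for $1||\sum w_jT_j$ (Theorem~\ref{eptas}(a)).

\item {\bf Convex tardiness costs.} Suppose that job $j$ pays $g_j(T_j)$, where $g_j\geq0$ is convex and $g_j(0)=0$. If some schedule costs at most $U$, we find one with $\sum_jg_j\bigl(T_j/(1+\ve)\bigr)\leq U$ (Theorem~\ref{main}). This gives an EPTAS whenever $g_j(2x)=O(g_j(x))$ uniformly in $j$ and $x$ (Theorem~\ref{eptas}(b)). An example is $\sum_jw_jT_j^r$ for a fixed integer $r\geq 1$.

\item {\bf Norm objectives.} We give a PTAS for minimizing any ordered norm of the vector $(w_jT_j)_j$, and an EPTAS for the sum of its $\ell$ largest entries (Theorem~\ref{ordered}).
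\end{itemize}

Our function $F$ is triply exponential in $\poly(1/\ve)$, and we have not tried to improve it. Our results do not cover arbitrary job costs ($1||\sum f_j$) or release dates. Obtaining a PTAS in either setting is a natural next question.

\subsubsection*{Technical challenges and overview}
Tardiness is very sensitive to processing times. A single job with $p_j=d_j+1$ is late, and for large $d_j$ it is on time after a tiny relative change in $p_j$. So we cannot round processing times, and a guarantee that uses a slightly faster machine says nothing about the original instance. In the usual covering view of the problem~\cite{BansalP14,CheungMSV17}, the jobs that are overdue and unfinished at time $t$ must have total size at least $\sum_{j:d_j\leq t}p_j-t$. Each of these constraints has to be met with no error at all.

Alem\'an Espinosa, Ibrahimpur and Swamy~\cite{AIS26} face a similar difficulty with a single packing constraint, given by a monotone, symmetric norm. Their solution is the starting point of this paper. They put items of similar reward into buckets, guess how much reward the optimum collects from each bucket (an enumeration that they trace to Chekuri and Khanna~\cite{ChekuriK05}), and collect that reward using the smallest items of the bucket. Sizes are never rounded. The outcome is a list of candidates that is computed {\em without looking at the constraint}, and that contains a solution of nearly optimal reward whose sorted size vector is coordinate-wise no larger than that of the optimum.

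We cannot hope for one short list that handles all times $t$ together, so we apply the idea locally. We partition time hierarchically into cells, each having a constant number $K$ of children. We cut the time after each due date into pieces of geometrically growing length, each lying in one cell. These pieces can be bought independently of each other at a loss of $1+\ve$, because paying again for the early pieces of a job is cheap compared with its total cost (Section~\ref{reduction}). This step follows the reductions for weighted flow time of Batra, Garg and Kumar~\cite{BatraGK18} and Rohwedder and Wiese~\cite{RohwedderW21}, and it leaves us with a covering problem on a tree.

For weighted flow time, Armbruster, Rohwedder and Wiese~\cite{ARW23} solve the corresponding covering problem with a pseudo-polynomial dynamic program. That suffices there, since the input numbers can be made polynomially bounded~\cite{FeigeKL19}. No such preprocessing is known for tardiness, and a table indexed by amounts of processing would take time $(\sum_jp_j)^{O(K)}$.

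Instead, we build a {\em menu} for each cell and each amount of money spent in it (Section~\ref{tree}). Every way of spending this money is dominated, at all $K$ children simultaneously, by a menu entry that costs slightly more. We use the bucketing approach of~\cite{AIS26}, now taking the largest items first. We also merge the buckets of cheap items and sort those by ratio, as in the knapsack scheme of Ibarra and Kim~\cite{IbarraK75}, which makes the menus of {\em constant} size. A dynamic program then computes, for each cell and each cost, the least amount of coverage that the cell needs from its ancestors. (Tables indexed by cost go back to~\cite{IbarraK75}, and were used for flow time in~\cite{FeigeKL19}.) Since a menu does not depend on the needs of the children, we can fix an entry first and then handle the children one at a time. This keeps $K$ out of the exponent of the running time.

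\subsection*{Related work}
With unit weights, the problem is weakly NP-hard~\cite{DuL90} and solvable in pseudo-polynomial time~\cite{Lawler77}. With general weights, Cheng et al.~\cite{ChengNYL05} gave an $(n-1)$-approximation. FPTASes are known for a common due date~\cite{KellererS06} and for a fixed number of distinct due dates~\cite{KarakostasKW12}. Megow and Verschae~\cite{MegowV18} gave a PTAS for $\sum_jw_jf(C_j)$. There all jobs share one function $f$, so distinct due dates cannot be modeled.

For $1||\sum f_j$, H\"ohn, Mestre and Wiese~\cite{HohnMW18} gave a quasi-polynomial $(e+\ve)$-approximation through the covering version of unsplittable flow on a path. For that covering problem,~\cite{AntoniadisHMVW17} also gives a pseudo-polynomial scheme when intervals may be slightly enlarged, a relaxation close in spirit to the one in Theorem~\ref{main}. With release dates and preemption, Armbruster, Rohwedder and Wiese~\cite{ARW26} obtain factors of $2+\ve$ for general costs and $1+\ve$ for weighted tardiness. Their algorithms take quasi-polynomial time and assume quasi-polynomially bounded processing times. Our treatment of ordered norms uses the threshold-guessing method of Chakrabarty and Swamy~\cite{ChakrabartyS19}.

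\section{Preliminaries and notation}\label{prelim}
We write $[k]=\{1,\ldots,k\}$, $x^+=\max\{x,0\}$ and $p(S)=\sum_{j\in S}p_j$. Inequalities between vectors are coordinate-wise. Throughout, $q\geq2$ is an integer and $\dt=1/q$. The letter $F$ denotes a computable function, which may differ between statements.

\subsection{Problem definitions}
\begin{itemize}[leftmargin=*]
\item {\bf Scheduling with convex tardiness costs.} We have $n$ jobs with integers $p_j\geq1$ and $d_j\geq0$. (Jobs with $p_j=0$ can be run first at no cost.) Let $P=\sum_jp_j$. A schedule runs the jobs in some order from time $0$ without idling, so all $C_j$ and $T_j$ are integers in $[0,P]$. Each job has a convex function $g_j:\R_+\to\R_+$ with $g_j(0)=0$. At rational points, $g_j$ takes rational values that can be computed in polynomial time. The cost of a schedule is $\sum_jg_j(T_j)$. Weighted tardiness is the case $g_j(x)=w_jx$, with integers $w_j\geq0$.

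\item {\bf Prefix covering on a tree (\tc).} We have a rooted tree in which every internal node has $K$ children, numbered $1,\ldots,K$. Every leaf has a rational {\em demand}, which may be negative. Each item $e$ has an internal node as its {\em home}, a {\em range} $\{l_e,\ldots,r_e\}\subseteq[K]$, a size $p_e\geq0$, and prices $0\leq c_e(l_e)\leq\dots\leq c_e(r_e)$.

For each item $e$, a {\em selection} either skips $e$ or chooses a {\em stop} $u$ in its range. In the latter case it pays $c_e(u)$, and $e$ {\em covers} the children $l_e,\ldots,u$ of its home: every leaf in their subtrees receives $p_e$. A selection is feasible if every leaf receives at least its demand in total.
\end{itemize}

\subsection{Basic results}
Convexity and $g_j(0)=0$ imply that
\begin{equation}\label{scale}
g_j(\rho x)\leq\rho\,g_j(x)\qquad\text{for all }x\geq0,\ \rho\in[0,1].
\end{equation}
In particular, $g_j$ is non-decreasing. The next two claims are standard, and are proved in Appendix~\ref{append}.

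\begin{claim}\label{edd}
Let $D_1,\ldots,D_n\geq0$ satisfy $p(\{j:D_j\leq t\})\leq t$ for all $t\geq0$. Then running the jobs in non-decreasing order of $D_j$ gives $C_j\leq D_j$ for all $j$.
\end{claim}

\begin{claim}\label{ratio}
Consider items with sizes $p_e\geq0$ and weights $\omega_e>0$, listed in non-increasing order of $p_e/\omega_e$. If $I$ is an initial segment of the list and $J$ is any set of these items with $\omega(J)\leq\omega(I)$, then $p(J)\leq p(I)$.
\end{claim}

\section{Prefix covering on a tree}\label{tree}
We show that \tc{} can be solved almost optimally without violating any demand.

\begin{theorem}\label{treethm}
There is an algorithm that, given a \tc{} instance and a rational $U>0$, runs in time $F(K,q)\cdot\poly(\text{input size})$ and has the following guarantee. If some feasible selection has price at most $U$, then it returns a feasible selection of price at most $(1+\dt)^4U$.
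\end{theorem}

\subsection*{Proof of Theorem~\ref{treethm}}
We first simplify the prices. Let $\Gamma=(qK)^K$. Call an item {\em free} if all its prices are $0$. Call it {\em regular} if all its prices are integer powers of $1+\dt$ and $c_e(r_e)\leq\Gamma c_e(l_e)$.

\begin{lemma}\label{regular}
We can replace the items by at most $K$ times as many items, each free or regular, so that:
\begin{enumerate}[label=(\alph*),nosep]
\item the minimum price of a feasible selection grows by a factor of at most $(1+\dt)^2$;
\item every feasible selection of the new items yields a feasible selection of the old items of no larger price.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the range of item $e$ between $u$ and $u+1$ whenever $c_e(u)\leq c_e(u+1)/(qK)$. Each resulting part becomes an item, with the home, size and prices inherited from $e$. A stop of price $0$ forms a part by itself, which is free. In every other part, all prices are positive and consecutive prices have ratio less than $qK$. Round these prices up to powers of $1+\dt$. The part is then regular, since $(1+\dt)(qK)^{K-1}\leq\Gamma$.

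For (a), suppose that $e$ stops at $u$. Let the part containing $u$ stop at $u$, and let each earlier part stop at the end of its range. This covers the same children. There are fewer than $K$ earlier parts, and one that ends at $u'<u$ has unrounded price $c_e(u')\leq c_e(u'+1)/(qK)\leq c_e(u)/(qK)$. So we pay at most $(1+\dt)c_e(u)$ before rounding, and at most $(1+\dt)^2c_e(u)$ after it.

For (b), skip $e$ if all its parts are skipped, and otherwise stop $e$ at the largest stop of any of its parts. This costs no more than that part does. The parts have disjoint ranges, so no leaf receives less than before.
\end{proof}

From now on we work with the new items. A {\em local selection} $\sg$ at an internal node $v$ is a selection for the items with home $v$. Its {\em profile} is the vector $z_\sg\in\R^K$, where $z_\sg(u)$ is the total size of the items covering child $u$. The following lemma is the core of the algorithm. We prove it at the end of the section.

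\begin{lemma}[Menu lemma]\label{menulem}
For an internal node $v$ and a rational $X>0$, we can compute in time $F(K,q)\cdot\poly(\text{input size})$ a set $\menu(v,X)$ of at most $F(K,q)$ local selections at $v$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item every member of $\menu(v,X)$ has price at most $(1+\dt)X$;
\item for every local selection $\sg$ at $v$ of price at most $X$, some $\sg'\in\menu(v,X)$ satisfies $z_{\sg'}\geq z_\sg$.
\end{enumerate}
\end{lemma}

\paragraph{The algorithm.}
Let $m$ be the number of internal nodes; we may assume that $m\geq1$. Set $\eta=\dt U/m$ and $M=\lfloor(1+\dt)^3U/\eta\rfloor=O(qm)$.

A {\em plan} for a node $v$ assigns to every internal node $v'$ in the subtree of $v$ an integer {\em allowance} $x_{v'}\geq1$ and a member of $\menu(v',x_{v'}\eta)$. The {\em shortfall} of the plan is the maximum, over the leaves in this subtree, of the demand of the leaf minus the amount that it receives from the plan. For $b\in\{0,\ldots,M\}$, let $\need(v,b)$ be the least shortfall of a plan for $v$ with total allowance at most $b$, or $\infty$ if there is no such plan.

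We compute these values bottom-up. For a leaf $v$, $\need(v,b)$ is the demand of $v$. For a node $v$ with children $v_1,\ldots,v_K$, we use
\begin{equation}\label{rec}
\need(v,b)=\min_{\substack{1\leq x\leq b\\ \sg\in\menu(v,x\eta)}}\ \
\min_{b_1+\dots+b_K=b-x}\ \ \max_{u\in[K]}\ \bigl(\need(v_u,b_u)-z_\sg(u)\bigr),
\end{equation}
where the $b_u$ are nonnegative integers. If $\need(\text{root},M)\leq0$, we recover a plan attaining this value, convert its selection using Lemma~\ref{regular}(b), and return the result. Otherwise we report failure.

\paragraph{Analysis.}
Lemma~\ref{dptime} bounds the running time, and Lemma~\ref{dpfeas} shows that the algorithm does not fail.

\begin{lemma}\label{dptime}
Equation~\eqref{rec} is correct, and the table can be filled in time $F(K,q)\cdot\poly(\text{input size})$.
\end{lemma}

\begin{proof}
A plan for $v$ consists of a pair $(x,\sg)$ and one plan for each child, and these can be chosen independently. The local selection $\sg$ gives the same amount $z_\sg(u)$ to every leaf in the subtree of $v_u$. This proves~\eqref{rec}.

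Fix $v$, $x$ and $\sg$. Let $H_1(b)=\need(v_1,b)-z_\sg(1)$, and for $u=2,\ldots,K$, let
\[
H_u(b)=\min_{0\leq b'\leq b}\max\bigl\{H_{u-1}(b-b'),\ \need(v_u,b')-z_\sg(u)\bigr\}.
\]
The inner minimum in~\eqref{rec} equals $H_K(b-x)$, and all the values $H_u(b)$ take $O(KM^2)$ operations. There are at most $mM\cdot F(K,q)$ triples $(v,x,\sg)$. Every finite entry is a demand minus a sum of item sizes, so it has polynomial bit length.
\end{proof}

\begin{lemma}\label{dpfeas}
If the original instance has a feasible selection of price at most $U$, then $\need(\mathrm{root},M)\leq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{regular}(a), there is a feasible selection of the new items of price at most $(1+\dt)^2U$. Let $\sg_v$ be its local selection at $v$, and let $X_v$ be the price of $\sg_v$. Set $x_v=\lfloor X_v/\eta\rfloor+1$. Then
\[
\eta\sum_vx_v\leq(1+\dt)^2U+\dt U\leq(1+\dt)^3U,
\]
so $\sum_vx_v\leq M$. As $X_v\leq x_v\eta$, Lemma~\ref{menulem}(b) gives a member of $\menu(v,x_v\eta)$ whose profile is at least $z_{\sg_v}$. Under the resulting plan, every leaf receives at least as much as under the feasible selection.
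\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{treethm}]
A plan for the root with shortfall at most $0$ is a feasible selection. If its total allowance is at most $M$, then by Lemma~\ref{menulem}(a) its price is at most $(1+\dt)M\eta\leq(1+\dt)^4U$. The theorem now follows from Lemmas~\ref{regular}(b), \ref{dptime} and~\ref{dpfeas}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{menulem}]
In every selection that we construct, each free item stops at the end of its range. So we need only consider the regular items with home $v$.

Define the {\em weight} of such an item to be $\omega_e=c_e(l_e)$. Its {\em shape} consists of its range and the ratios $c_e(u)/\omega_e$ for $u$ in the range. These ratios are powers of $1+\dt$ in $[1,\Gamma]$, so the number of shapes is at most $S=K^2\bigl(1+\lfloor\log_{1+\dt}\Gamma\rfloor\bigr)^K$. Let
\[
\Delta=\frac{\dt X}{2S\Gamma},\qquad L=\frac X\Delta=2qS\Gamma .
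\]
The integer $L$ depends only on $K$ and $q$.

\medskip\noindent{\em Buckets.}
We skip all items of weight more than $X$, as does every selection of price at most $X$. The items of a given shape and a given weight in $(\Delta,X]$ form a {\em heavy bucket}. All items of a given shape and of weight at most $\Delta$ form one {\em light bucket}. There are at most $S(2+\log_{1+\dt}L)$ buckets, and at most $S$ of them are light.

For a bucket $B$, write $\{l_B,\ldots,r_B\}$ for the common range and $\gamma_B(u)$ for the common ratios, and set $\gamma_B(l_B-1)=0$. Let $\Delta_B$ be the common weight if $B$ is heavy, and let $\Delta_B=\Delta$ if $B$ is light. Sort each bucket in non-increasing order of $p_e/\omega_e$. For a heavy bucket, this is the order of non-increasing size.

\medskip\noindent{\em Guesses.}
A {\em guess} consists of integers $L\geq N_B(l_B)\geq\dots\geq N_B(r_B)\geq0$ for every bucket $B$. The number of guesses is bounded by a function of $K$ and $q$.

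Given a guess, let $I_B(u)$ be the shortest initial segment of $B$ with weight at least $N_B(u)\Delta_B$, or all of $B$ if there is none. Then $I_B(l_B)\supseteq\dots\supseteq I_B(r_B)$. Hence there is a local selection in which the items of $B$ covering child $u$ are exactly $I_B(u)$: an item stops at the last $u$ for which it lies in $I_B(u)$, and is skipped if there is no such $u$. We put this selection into $\menu(v,X)$ if its price is at most $(1+\dt)X$. This gives (a).

\medskip\noindent{\em Domination.}
Let $\sg$ have price at most $X$, and let $J_B(u)$ be the set of items of $B$ that cover child $u$ under $\sg$. Writing each price as a telescoping sum, we get
\begin{equation}\label{price}
\text{price of }\sg=\sum_B\sum_{u=l_B}^{r_B}\bigl(\gamma_B(u)-\gamma_B(u-1)\bigr)\,\omega(J_B(u)),
\end{equation}
where all coefficients are nonnegative. The sets $J_B(u)$ shrink as $u$ grows. Also, $\omega(J_B(u))\leq X$, because an item that is not skipped costs at least its weight. So $N_B(u)=\lceil\omega(J_B(u))/\Delta_B\rceil$ defines a guess. Let $\sg'$ be the selection built from it.

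If $B$ is heavy, then $I_B(u)$ and $J_B(u)$ have the same number of items, and so the same weight. If $B$ is light, then
\[
\omega(J_B(u))\ \leq\ \omega(I_B(u))\ \leq\ \omega(J_B(u))+2\Delta .
\]
The lower bound holds because $I_B(u)$ either has weight at least $N_B(u)\Delta$ or is all of $B$. For the upper bound, we lose at most $\Delta$ in the ceiling and at most $\Delta$ with the last item of $I_B(u)$.

In both cases, Claim~\ref{ratio} gives $p(I_B(u))\geq p(J_B(u))$. Summing over the buckets whose range contains $u$ shows that $z_{\sg'}(u)\geq z_\sg(u)$. Finally,~\eqref{price} also holds for $\sg'$, with $I_B$ in place of $J_B$. So the price of $\sg'$ exceeds that of $\sg$ by at most $\sum_{B\text{ light}}2\Delta\gamma_B(r_B)\leq2\Delta S\Gamma=\dt X$. Thus $\sg'\in\menu(v,X)$, which proves (b).
\end{proof}

\section{A reduction for convex tardiness costs}\label{reduction}
We now reduce the scheduling problem to \tc{} with constant $K$, and obtain our main technical result.

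\begin{theorem}\label{main}
There is an algorithm that, given an instance with convex tardiness costs and rationals $U>0$ and $\ve\in(0,1]$, runs in time $F(\ve)\cdot\poly(\text{input size})$ and has the following guarantee. If some schedule has cost at most $U$, then it returns a schedule with
\[
\sum_jg_j\Bigl(\frac{T_j}{1+\ve}\Bigr)\leq U.
\]
\end{theorem}

\subsection*{Proof of Theorem~\ref{main}}
Let $q=\lceil12/\ve\rceil$, so that $(1+\dt)^6\leq\exp(\ve/2)\leq1+\ve$. Let $k=6q^3+1$, which is odd, and let $K=2^k$. We build one \tc{} instance for each pair $(\alpha,\beta)\in\{0,\ldots,k-1\}^2$. The parameter $\alpha$ shifts the lengths of the cells, and $\beta$ shifts their positions. We use an odd number of positional shifts, as in Chan~\cite{Chan98}, so that they are evenly spread at every level.

\paragraph{Cells.}
For $i\geq0$, let $\ld_i=2^{\,ik-\alpha-\lceil\log_2(q+1)\rceil}$. Thus $\ld_{i+1}=K\ld_i$ and $(q+1)\ld_0\leq1$. Let $h\geq1$ be the least index with $\ld_h>kP$, and let $s=\beta\ld_h/k$. For $0\leq i\leq h$, define the grid $G_i=\ld_i\Z-s$, so that $G_0\supseteq G_1\supseteq\dots\supseteq G_h$.

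A {\em level-$i$ cell} is an interval $[y,y+\ld_i)$ with $y\in G_i$. For $i\geq1$, its children are the $K$ cells of level $i-1$ inside it, numbered from left to right. The {\em root} is the level-$h$ cell $[-s,\ld_h-s)$. It contains $[0,P]$, since $\ld_h-s\geq\ld_h/k>P$.

\paragraph{Pieces.}
For a job $j$ and $0\leq i\leq h$, let $a_{j,i}$ be the first point of $G_i$ that is at least $d_j+q\ld_i$. Then
\begin{equation}\label{abounds}
d_j+q\ld_i\ \leq\ a_{j,i}\ <\ d_j+(q+1)\ld_i .
\end{equation}
It follows that $d_j<a_{j,0}<d_j+1$, that $a_{j,i}$ increases with $i$, and that $a_{j,h}>P$.

For $0\leq i<h$, cut the interval $[a_{j,i},a_{j,i+1})$ at the points of $G_{i+1}$. We call the resulting intervals the {\em level-$i$ pieces} of $j$; by~\eqref{abounds}, there are at most $q+2$ of them. Each is a union of consecutive children of one level-$(i+1)$ cell, which we call its home. We discard the pieces that start at time $P$ or later. The remaining pieces of $j$ are disjoint, they cover $[a_{j,0},P)$, and their homes lie inside the root.

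\paragraph{The \tc{} instance.}
The internal nodes are the root and all cells inside it that contain the home of some piece. The other children of these cells are the leaves, and they partition the root. There are $O(nqh^2)$ internal nodes, and $h=O(1+\log P)$.

Each piece of job $j$ becomes an item of size $p_j$, whose range consists of the children that form the piece. Stopping at a child with right endpoint $y$ has price
\[
g_j\Bigl(\frac{y-d_j}{1+\dt}\Bigr).
\]
Let $\dem(t)=p(\{j:a_{j,0}\leq t\})-t^+$. The demand of a leaf is the maximum of $\dem(t)$ over all $t$ in the leaf. This maximum is easy to compute, as it is attained at the left endpoint of the leaf or at one of the points $a_{j,0}$.

Given a selection, let $\cov(t)$ be the total size of the items that cover a cell containing $t$. This is the amount received by the leaf containing $t$. So a selection is feasible if and only if $\cov(t)\geq\dem(t)$ for all $t$ in the root.

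\paragraph{The algorithm.}
For each pair $(\alpha,\beta)$, we run the algorithm of Theorem~\ref{treethm} with price bound $(1+\dt)U$. We take the cheapest feasible selection found, and turn it into a schedule using Lemma~\ref{sound}.

\paragraph{Analysis.}
The next two lemmas translate between selections and schedules.

\begin{lemma}\label{sound}
For any $(\alpha,\beta)$, a feasible selection of price $X$ can be turned in polynomial time into a schedule with $\sum_jg_j\bigl(T_j/(1+\dt)\bigr)\leq X$.
\end{lemma}

\begin{proof}
Let $D_j$ be the largest right endpoint of a cell covered by an item of $j$. If all items of $j$ are skipped, let $D_j=a_{j,0}$. In both cases $D_j\geq a_{j,0}$.

Fix $t\in[0,P)$. The pieces of $j$ are disjoint, so $j$ contributes to $\cov(t)$ at most once, and it does so only if $a_{j,0}\leq t<D_j$. Hence
\[
p(\{j:D_j\leq t\})\ \leq\ p(\{j:a_{j,0}\leq t\})-\cov(t)\ \leq\ t .
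\]
For $t\geq P$, the bound $p(\{j:D_j\leq t\})\leq t$ is trivial. So Claim~\ref{edd} gives a schedule with $C_j\leq D_j$ for all $j$.

If all items of $j$ are skipped, then $C_j<d_j+1$, and so $T_j=0$ by integrality. Otherwise, $g_j\bigl(T_j/(1+\dt)\bigr)\leq g_j\bigl((D_j-d_j)/(1+\dt)\bigr)$, which is the price paid for one of the items of $j$.
\end{proof}

\begin{lemma}\label{complete}
If some schedule has cost $X$, then for some pair $(\alpha,\beta)$ there is a feasible selection of price at most $(1+\dt)X$.
\end{lemma}

\begin{proof}
Let $C_j$ and $T_j$ refer to the given schedule, and choose $(\alpha,\beta)$ uniformly at random. Let each item of job $j$ cover those cells of its piece that start before $C_j$. These cells form a prefix of the piece, so this is a selection. The cells covered by the items of $j$ include all of $[a_{j,0},C_j)$. Since $p(\{j:C_j\leq t\})\leq t^+$, we get
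\[
\cov(t)\ \geq\ p(\{j:a_{j,0}\leq t\})-p(\{j:C_j\leq t\})\ \geq\ \dem(t).
\]
So the selection is feasible. It remains to show that the expected price of the items of each job $j$ is at most $(1+\dt)g_j(T_j)$.

If $T_j=0$, then $C_j<a_{j,0}$ and all items of $j$ are skipped. So suppose that $T:=T_j\geq1$, in which case $C_j>a_{j,0}$. Consider the last cell covered by an item of $j$, and let $i$ be its level. It starts in $[a_{j,i},C_j)$, so~\eqref{abounds} gives $\ld_i\leq\dt T$. Its right endpoint is therefore at most $d_j+(1+\dt)T$, and the item that stops there has price at most $g_j(T)$.

Every other item of $j$ that is not skipped covers its whole piece, and this piece ends at some point $y\in(d_j,C_j)$. By~\eqref{scale}, the price of the item is at most $\frac{y-d_j}{T}\,g_j(T)$. Distinct pieces of $j$ have distinct right endpoints. Let $Y$ be the set of these endpoints that lie in $(d_j,C_j)$, and let $Z=\sum_{y\in Y}(y-d_j)/T$. It suffices to show that $\mathbb E[Z]\leq\dt$.

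Say that $y\in Y$ has {\em type} $i\in[h]$ if it is the right endpoint of a piece of level $i-1$. Then $y\in G_i$ and $d_j<y\leq a_{j,i}<d_j+(q+1)\ld_i$. Note also that each power of $2$ occurs among the lengths $\ld_i$ for at most one value of $\alpha$, that is, with probability at most $1/k$. We bound the contributions of short and long types separately.

\medskip\noindent{\em Types $i$ with $\ld_i\leq T$.}
There are at most $q+1$ points of type $i$, and each contributes at most $(q+1)\ld_i/T$ to $Z$. The expected total contribution of these types is thus at most
\[
\frac{(q+1)^2}{k}\sum_{r\in\Z:\,2^r\leq T}\frac{2^r}{T}\ \leq\ \frac{2(q+1)^2}{k}.
\]

\noindent{\em Types $i$ with $\ld_i>T$.}
Let $i^*$ be the least index with $\ld_{i^*}>T$, and write $\ld=\ld_{i^*}$. This index is at most $h$, and does not depend on $\beta$. The grids are nested, so all points of these types lie in $G_{i^*}$. The interval $(d_j,C_j)$ has length $T<\ld$, so it contains at most one point of $G_{i^*}$, and that point contributes at most $1$ to $Z$.

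Fix $\alpha$. We have
\[
G_{i^*}=\frac{\ld}{k}\Bigl(k\Z-\beta\cdot\frac{\ld_h}{\ld}\Bigr).
\]
The integer $\ld_h/\ld$ is a power of $2$, and hence is coprime to $k$. So as $\beta$ varies, the $k$ sets $G_{i^*}$ partition $\frac\ld k\Z$. The interval $(d_j,C_j)$ contains at most $kT/\ld+1$ points of $\frac\ld k\Z$, so it meets $G_{i^*}$ with probability at most $T/\ld+1/k$. Averaging over $\alpha$, the expected contribution of these types is at most
\[
\frac1k\sum_{r\in\Z:\,2^r>T}\frac{T}{2^r}+\frac1k\ \leq\ \frac3k .
\]

Altogether, $\mathbb E[Z]\leq\bigl(2(q+1)^2+3\bigr)/k\leq6q^2/k\leq\dt$, where we use $q\geq2$.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{main}]
Suppose that some schedule has cost at most $U$. By Lemma~\ref{complete} and Theorem~\ref{treethm}, we find a feasible selection of price at most $(1+\dt)^5U$. By~\eqref{scale} and Lemma~\ref{sound}, the resulting schedule satisfies
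\[
\sum_jg_j\Bigl(\frac{T_j}{1+\ve}\Bigr)\leq\sum_jg_j\Bigl(\frac{T_j}{(1+\dt)^6}\Bigr)
\leq\frac1{(1+\dt)^5}\sum_jg_j\Bigl(\frac{T_j}{1+\dt}\Bigr)\leq U.
\]
We solve $k^2$ instances of \tc, each of size $F(\ve)\cdot\poly(\text{input size})$, and $K$ and $q$ depend only on $\ve$. This gives the running time.
\end{proof}

\begin{remark}
Convexity enters the proof only through~\eqref{scale}. So Theorem~\ref{main} holds for all nonnegative $g_j$ such that $g_j(0)=0$ and $g_j(x)/x$ is non-decreasing.
\end{remark}

\section{Approximation results for weighted tardiness}\label{results}
We now derive the approximation schemes from Theorem~\ref{main}.

\begin{theorem}\label{eptas}
\
\begin{enumerate}[label=(\alph*),nosep]
\item There is an EPTAS for $1||\sum w_jT_j$.
\item For every fixed $R\geq2$, there is an EPTAS for convex tardiness costs that satisfy $g_j(2x)\leq R\,g_j(x)$ for all jobs $j$ and all $x\geq0$.
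\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is a special case of part (b) with $R=2$. For part (b), let $\ve\in(0,1]$ and $\ve'=\ve/(3R)$. By convexity,
\[
g_j\bigl((1+\ve')x\bigr)\leq(1-\ve')g_j(x)+\ve'g_j(2x)\leq(1+\ve/3)\,g_j(x).
\]
So if $U>0$ is at least the optimal cost $\OPT$, then Theorem~\ref{main} with accuracy $\ve'$ returns a schedule of cost at most $(1+\ve/3)U$.

If $g_j(1)=0$, then $g_j$ is identically zero by the doubling condition. We may assume that this is not the case for all jobs. Let $g_{\min}$ be the least positive value of $g_j(1)$. Since tardiness is integral, every schedule has cost $0$ or cost in $[g_{\min},\sum_jg_j(P)]$.

We try $U=(1+\ve/3)^ig_{\min}/2$ for $i=0,1,\ldots$, up to the first value that exceeds $\sum_jg_j(P)$, and return the best schedule found. If $\OPT=0$, then the first trial gives cost less than $g_{\min}$, and hence cost $0$. Otherwise, some trial has $\OPT\leq U\leq(1+\ve/3)\OPT$, and gives cost at most $(1+\ve/3)^2\OPT\leq(1+\ve)\OPT$.
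\end{proof}

\section{Refinements: ordered norms}\label{norms}
For $y\in\R_+^n$, let $y^\downarrow_\ell$ be its $\ell$-th largest entry, and let $\Top_\ell(y)$ be the sum of its $\ell$ largest entries. An {\em ordered norm} has the form $f=\sum_{\ell\in[n]}\mu_\ell\Top_\ell$, where the rationals $\mu_\ell\geq0$ are part of the input and are not all zero. We use the standard fact (see, e.g.,~\cite{ChakrabartyS19}) that
\begin{equation}\label{top}
\Top_\ell(y)\leq\ell\theta+\sum_j(y_j-\theta)^+\quad\text{for all }\theta\geq0,\text{ with equality for }\theta=y^\downarrow_\ell .
\end{equation}
The functions $(x-\theta)^+$ do not obey a doubling condition. But norms are homogeneous, so the guarantee of Theorem~\ref{main} is enough.

\begin{theorem}\label{ordered}
There is a PTAS for minimizing $f(w_1T_1,\ldots,w_nT_n)$ for a given ordered norm $f$. For $f=\Top_\ell$, there is an EPTAS.
\end{theorem}

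\begin{proof}
Let $\ve\in(0,1]$. Let $T^*_j$ be the tardiness of $j$ in an optimal schedule, and let $o=(w_jT^*_j)_j$. If $o=0$, then Theorem~\ref{eptas}(a) finds an optimal schedule. So assume that $1\leq o^\downarrow_1\leq Pw_{\max}$, where $w_{\max}=\max_jw_j$.

For $\ell\in[n]$, let $\ell'$ be the largest number of the form $\lceil(1+\ve)^i\rceil$, with $i\geq0$ an integer, that is at most $\ell$. Then $\ell\leq(1+\ve)\ell'$. Let $\theta_\ell$ be $\max\{o^\downarrow_{\ell'},\ve o^\downarrow_1/n\}$ rounded up to a power of $1+\ve$.

There are $O(\log(2Pw_{\max})/\ve)$ choices for $\theta_1$. Given $\theta_1$, the vector $\theta$ is determined by a non-increasing sequence of at most $N$ exponents from a range of size $N$, where $N=O(\log(2n/\ve)/\ve)$. There are $2^{O(N)}$ such sequences, which is polynomial for fixed $\ve$. So by enumeration we may assume that we know $\theta$. If $f=\Top_\ell$, then only $\theta_\ell$ matters, and there are only $O(\log(2nPw_{\max}/\ve)/\ve)$ choices.

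Since $\theta_\ell\geq o^\downarrow_{\ell'}$, the equality case of~\eqref{top} gives
\[
\ell\theta_\ell+\sum_j(o_j-\theta_\ell)^+
\leq(1+\ve)^2\bigl(\ell'o^\downarrow_{\ell'}+\ve o^\downarrow_1\bigr)+\sum_j(o_j-o^\downarrow_{\ell'})^+
\leq(1+\ve)^3\,\Top_\ell(o).
\]
Define $A=\sum_\ell\mu_\ell\,\ell\,\theta_\ell$ and $g_j(x)=\sum_\ell\mu_\ell(w_jx-\theta_\ell)^+$. Each $g_j$ is convex and nonnegative, with $g_j(0)=0$. By~\eqref{top} and the bound above, the number $V^*=A+\sum_jg_j(T^*_j)$ lies between $f(o)$ and $(1+\ve)^3f(o)$.

Let $V$ be the least power of $1+\ve$ that exceeds $V^*$. We can also enumerate $V$, because $f(o)/\sum_\ell\mu_\ell$ lies in $[1,nPw_{\max}]$. Apply Theorem~\ref{main} with $U=V-A>\sum_jg_j(T^*_j)$. By homogeneity and~\eqref{top}, the schedule returned satisfies
\[
f(w_1T_1,\ldots,w_nT_n)\leq(1+\ve)\Bigl(A+\sum_jg_j\Bigl(\frac{T_j}{1+\ve}\Bigr)\Bigr)\leq(1+\ve)V\leq(1+\ve)^5f(o).
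\]
We return the best schedule over all guesses, and rescale $\ve$.
\end{proof}

\appendix
\section{Proofs omitted from Section~\ref{prelim}}\label{append}

\begin{proof}[Proof of Claim~\ref{edd}]
Every job $j'$ that runs no later than $j$ has $D_{j'}\leq D_j$. So $C_j\leq p(\{j':D_{j'}\leq D_j\})\leq D_j$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{ratio}]
This is clear if $J\subseteq I$. Otherwise, let $\rho$ be the largest ratio $p_e/\omega_e$ in $J\setminus I$. Every item of $I$ has ratio at least $\rho$, and $\omega(I\setminus J)\geq\omega(J\setminus I)$. Hence
$p(I\setminus J)\geq\rho\,\omega(I\setminus J)\geq\rho\,\omega(J\setminus I)\geq p(J\setminus I)$.
\end{proof}

\end{document}
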